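\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Hyp}{\mathcal{H}}

\title{Proper Interactive Learning of DNF Formulas\\ Requires Exponentially Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many membership and equivalence queries are needed to learn a DNF formula exactly when the learner's proposals must themselves be DNF formulas. Since the work of Hellerstein, Pillaipakkamnatt, Raghavan and Wilkins in the mid-1990s, it has been open whether polynomially many queries of polynomial size suffice given unlimited computation, or equivalently, whether DNF formulas have polynomial certificates. We show that they do not: on $n$ variables, $2^{\Omega(n)}$ queries are necessary.

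More generally, if the target has $t$ terms and proposals may have $m$ terms, where $n^4\le t\le m\le 2^{cn}$ for a constant $c>0$, the optimal number of queries is $2^{\Theta(n\log t/\log m)}$. The upper bound is deterministic and uses only equivalence queries. The lower bound is unconditional, and allows randomization, membership queries, and CNF as well as DNF proposals.

Both bounds come from weighted medians of the candidate formulas. For the upper bound, the learner rounds a median to a DNF formula. For the lower bound, the teacher answers according to a median on which the candidates are almost unanimous at every input, but which has no small formula of depth two.
\end{abstract}

\section{Introduction}\label{sec:intro}

An interactive learning system repeatedly shows its current classifier to a user and asks for corrections. The user must be able to read what is proposed, so it is natural to insist that proposals be of the same simple kind as the classifier being learned. Learning under this restriction is called \emph{proper}. The most studied readable classifiers are lists of sufficient conditions, i.e., formulas in disjunctive normal form (DNF).

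The standard model of such an interaction is due to Angluin~\cite{angluin88}. In an \emph{equivalence query}, the learner proposes a formula, and is told that it is correct or is shown an input on which it errs. In a \emph{membership query}, the learner asks for the label of an input of its choice. If proposals are unrestricted, the Halving Algorithm~\cite{littlestone88} learns DNF formulas with polynomially many queries. Bshouty et al.~\cite{bcgkt96} showed that polynomial-size proposals of depth three are already enough. When proposals must be DNF formulas, the following is known.

\begin{itemize}
\item Without membership queries, polynomially many queries of polynomial size do not suffice~\cite{angluin90}. Hellerstein and Raghavan~\cite{hr05} showed that the complexity is then $2^{\widetilde\Theta(\sqrt n)}$ for polynomial-size targets on $n$ variables.

\item With membership queries, Feldman~\cite{feldman09} ruled out polynomial \emph{time} unless $\mathrm{NP}=\mathrm{RP}$. This gives no bound on the number of queries when computation is free.

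\item With membership queries and free computation, Hellerstein et al.~\cite{hprw96} and Heged\H{u}s~\cite{hegedus95} characterized learnability by \emph{certificates}. Polynomially many queries of polynomial size suffice if and only if every function that needs a very large formula has a small set of inputs that rules out all small formulas. Such certificates exist for several subclasses of DNF~\cite{afks06}. For general DNF, the strongest lower bound we are aware of is that of~\cite{hr05}, which applies to proposals that exceed the target in size by a small polynomial factor. The question for proposals of arbitrary polynomial size has, to our knowledge, remained open.
\end{itemize}

This article answers that question in the negative, and determines the tradeoff between the number of queries and the size of the proposals up to a constant factor in the exponent.

Our starting point is the framework of Emamjomeh-Zadeh and Kempe~\cite{ek17}, which builds on binary search in graphs~\cite{eks16}. There, the learner puts weights on the candidate models and proposes a weighted median, so that every response eliminates much of the weight. When the median is not a legal proposal, as happens for hyperplanes, they round it to one that respects all sufficiently lopsided votes. We use this idea on both sides of the interaction. The learner can round a median to a DNF formula, at a price that we compute. The \emph{teacher} can answer all queries according to a median. If the vote is almost unanimous at every input, these answers eliminate almost nothing, and if the median is not a legal proposal, the teacher never runs out of counterexamples.

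The main work is to find weights with both properties. Unanimity is needed at \emph{every} input, because a membership query can be aimed at any input on which the vote is split. We obtain the following results.\footnote{We write $\log$ for the binary logarithm and $\ln$ for the natural one.}

\begin{enumerate}
\item For targets with $t$ terms and proposals with $m$ terms, the number of queries is $2^{\Theta(n\log t/\log m)}$ (Section~\ref{sec:dnf}). With polynomial-size proposals, this is $2^{\Theta(n)}$. Whatever proposals are used, their size or their number must reach $2^{\Omega(\sqrt{n\log t})}$, and this is tight. Thus, in the range of parameters we consider, membership queries change the exponent by at most a constant factor.

\item Exponential lower bounds persist just beyond two classes that are known to be properly learnable (Section~\ref{sec:restricted}). They hold when Horn clauses are allowed a second unnegated variable, and when read-twice formulas are allowed a third occurrence of each variable.
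\end{enumerate}

\section{Learning Framework}\label{sec:framework}

We identify an input $x\in\{0,1\}^n$ with the set of its ones, a subset of $[n]$, and write $|x|$ for its size. The learner knows a class $\Sigma$ of Boolean functions containing the unknown \emph{target}, and a class $\Hyp\supseteq\Sigma$ of legal \emph{proposals}. The teacher answers a membership query $x$ with the target's value at $x$. It answers an equivalence query $h\in\Hyp$ with ``correct'' if $h$ is the target, and otherwise with an input of its choice on which the two differ.

A randomized learner \emph{uses $q$ queries} if, for every target and every teacher, it outputs the target after at most $q$ queries with probability at least $\frac12$. Its computation is unrestricted, and its final output need not belong to $\Hyp$.

Both of our bounds are expressed through one quantity.

\begin{definition}[Dissent]\label{def:dissent}
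For a probability distribution $\mu$ on $\Sigma$ and any Boolean function $h$, let
\[
\Phi_\mu(h):=\max_{x\in\{0,1\}^n}\ \Pr_{g\sim\mu}\,[g(x)\ne h(x)].
\]
\end{definition}

This is the potential of~\cite{ek17}, specialized to the hypercube whose nodes are truth tables. It is the largest weight that can survive a counterexample to $h$. A weighted median in this hypercube is a pointwise majority vote, and has $\Phi_\mu\le\frac12$. Conversely, if $\Phi_\mu(f)<\frac12$, then $f$ is the unique median.

\subsection{Algorithm and Guarantees}

Algorithm~\ref{alg:learn} is the noise-free algorithm of~\cite{ek17}, with proposals restricted to $\Hyp$. We include the short proof of its guarantee.

\begin{algorithm}[ht]
\caption{\sc Learning with Approximate Medians}\label{alg:learn}
\begin{algorithmic}[1]
\STATE $S\leftarrow\Sigma$.
\LOOP
\STATE Let $\mu$ be uniform on $S$, and propose an $h\in\Hyp$ minimizing $\Phi_\mu(h)$.
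\IF{$h$ is correct}
\RETURN $h$.
\ENDIF
\STATE Let $x$ be the counterexample, and set $S\leftarrow\{g\in S\mid g(x)\ne h(x)\}$.
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{proposition}[\cite{ek17}]\label{prop:learner}
Suppose that for every distribution $\mu$ on $\Sigma$, some $h\in\Hyp$ has $\Phi_\mu(h)\le1-\delta$. Then Algorithm~\ref{alg:learn} makes at most $1+\delta^{-1}\ln|\Sigma|$ queries.
\end{proposition}

\begin{proof}
After $q$ counterexamples, $|S|\le(1-\delta)^q|\Sigma|\le e^{-\delta q}|\Sigma|$. The target is never removed from $S$, so $q\le\delta^{-1}\ln|\Sigma|$.
\end{proof}

\subsection{The Median as a Teacher}

The next statement turns the same potential against the learner. It is a distributional form of the certificate argument of~\cite{hprw96,hegedus95}, and is closely related to Angluin's approximate fingerprints~\cite{angluin90}.

\begin{theorem}\label{thm:teacher}
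Suppose that $\Phi_\mu(f)\le\delta$ for a distribution $\mu$ on $\Sigma$ and a function $f\notin\Hyp$.
\begin{enumerate}
\item On every set of fewer than $1/\delta$ inputs, some member of $\Sigma$ agrees with $f$.
\item Every randomized learner with membership queries and proposals from $\Hyp$ uses at least $\frac1{2\delta}-1$ queries.
\end{enumerate}
\end{theorem}

\begin{proof}
The first part is a union bound.

For the second, fix for each function $h\ne f$ an input $x_h$ with $h(x_h)\ne f(x_h)$. This defines $x_h$ for every $h\in\Hyp$. Draw the target $g$ from $\mu$. The teacher answers a proposal $h$ with $x_h$ whenever this is a counterexample for $g$, and gives any legal answer otherwise.

Fix the learner's random choices. Consider a fictitious run, cut off after $q$ queries, in which each membership query $x$ is answered with $f(x)$ and each proposal $h$ with $x_h$. Let $X$ consist of the inputs queried or returned in this run. If the run ends with an output $h^*\ne f$, add $x_{h^*}$ to $X$. Then $|X|\le q+1$, and $X$ does not depend on $g$.

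Suppose that $g$ agrees with $f$ on $X$. By induction on the queries, the real run coincides with the fictitious one. So the learner produces no output within $q$ queries, or outputs $f$, or outputs $h^*\ne f$. The function $f$ is not the target, because $f\notin\Sigma$. Neither is $h^*$, because $h^*(x_{h^*})\ne f(x_{h^*})=g(x_{h^*})$.

Hence, the learner succeeds only if $g$ differs from $f$ somewhere on $X$, which has probability at most $(q+1)\delta$. Averaging over the learner's random choices gives $(q+1)\delta\ge\frac12$.
\end{proof}

\section{Application I: Learning a DNF Formula}\label{sec:dnf}

A \emph{term} is a conjunction of literals, and a \emph{clause} is a disjunction of literals. Let $\Sigma_t$ be the class of functions on $n$ variables that are disjunctions of at most $t$ terms. Let $\Hyp_m$ be the class of functions that are disjunctions of at most $m$ terms or conjunctions of at most $m$ clauses. We have not tried to optimize the constants below.

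\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large, let $t$ be an integer, and suppose that $n^4\le t\le m\le2^{n/10^4}$. Write
\[
\Lambda:=\frac{n\log t}{\log m}.
\]
\begin{enumerate}
\item A deterministic learner identifies every target in $\Sigma_t$ with at most $2^{5\Lambda}$ equivalence queries, each a DNF formula with at most $m$ terms.
\item Every randomized learner for $\Sigma_t$ with membership queries and proposals from $\Hyp_m$ uses at least $2^{\Lambda/10^4}$ queries.
\end{enumerate}
\end{theorem}

Substituting $m=n^c$ and $m=2^{\sqrt{n\log t}}$, respectively, gives the following.

\begin{corollary}\label{cor:main}
Consider learners with membership queries and DNF proposals.
\begin{enumerate}
\item For every constant $c\ge4$, learning formulas with $n^4$ terms from proposals with at most $n^c$ terms takes $2^{\Theta(n)}$ queries.
\item For $n^4\le t\le2^{n/10^8}$, the least $K$ such that $\Sigma_t$ can be learned with $K$ queries and proposals of at most $K$ terms is $2^{\Theta(\sqrt{n\log t})}$.
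\end{enumerate}
\end{corollary}

The lower bound rests on the following construction.

\begin{proposition}\label{prop:median}
Under the assumptions of Theorem~\ref{thm:main}, there are a distribution $\mu$ on $\Sigma_t$ and a function $f\notin\Hyp_m$ with
\[
\Phi_\mu(f)\le2^{-\Lambda/6192}.
\]
Moreover, $\mu$ is supported on DNF formulas with at most $t$ terms in which each term has at most two unnegated variables.
\end{proposition}

Following~\cite{hprw96}, DNF formulas \emph{have polynomial certificates} if there are polynomials $p,q$ with the following property: whenever a function $f$ on $n$ variables has no DNF formula with at most $p(n,t)$ terms, there is a set of at most $q(n,t)$ inputs on which no member of $\Sigma_t$ agrees with $f$. Apply Proposition~\ref{prop:median} with $t=n^4$ and $m=\max\{t,p(n,t)\}$, so that $\Lambda=\Omega(n)$. The first part of Theorem~\ref{thm:teacher} then yields:

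\begin{corollary}\label{cor:certificates}
DNF formulas do not have polynomial certificates. For every polynomial $p$, certificates of size $2^{\Omega(n)}$ are necessary already for $t=n^4$.
\end{corollary}

\subsection{Rounding the Median}

We begin with the upper bound. As in the treatment of hyperplanes in~\cite{ek17}, a proposal only has to follow the vote where the vote is lopsided. We find such a proposal by sampling candidates, as in~\cite{bcgkt96}.

\begin{lemma}\label{lem:round}
Let $r\ge1$ be an integer, and let $\delta=\frac14\cdot2^{-n/r}$. For every distribution $\mu$ on $\Sigma_t$, there is a DNF formula $h$ with at most $4^{r-1}t^r$ terms and $\Phi_\mu(h)\le1-\delta$.
\end{lemma}

\begin{proof}
Draw $g_1,\dots,g_{2r-1}$ independently from $\mu$, and let $h$ be their majority,
\[
h=\bigvee_{|I|=r}\ \bigwedge_{i\in I}g_i .
\]
Multiplying out gives at most $\binom{2r-1}{r}t^r\le4^{r-1}t^r$ terms.

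Call an input \emph{lopsided} if one of its two labels has weight at least $1-\delta$. At such an input, $h$ takes the other label with probability at most $4^{r-1}\delta^r=2^{-n}/4$. By a union bound, some outcome $h$ takes the heavier label at all lopsided inputs.

For this $h$, the weight disagreeing with $h$ at a lopsided input is at most $\delta\le1-\delta$. At any other input, both labels have weight less than $1-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Part 1]
Let $\lambda=\log m/\log t\ge1$ and $r=\lfloor(\lambda+1)/2\rfloor$. Then $2r-1\le\lambda\le3r$. The formulas of Lemma~\ref{lem:round} have at most $4^{r-1}t^r\le t^{2r-1}\le m$ terms, and $n/r\le3\Lambda$. Since $|\Sigma_t|\le(3^n+1)^t\le4^{nt}$, Proposition~\ref{prop:learner} bounds the number of queries by
\[
1+4\cdot2^{3\Lambda}\cdot nt\ln4\ \le\ t^2\,2^{3\Lambda}\ \le\ 2^{5\Lambda}.
\]
The last step uses $\Lambda\ge\log t$.
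\end{proof}

\subsection{A Set of Rules with a Gap}\label{sec:gap}

We now turn to Proposition~\ref{prop:median}. A random term consisting of many negated variables often accepts an input with very few ones, and almost never accepts an input with many ones. A disjunction of such terms therefore gives an almost unanimous vote on very light inputs and on heavy inputs. On some inputs of intermediate weight, the vote is split, and membership queries could exploit this.

To repair the vote, we add to every candidate the same polynomial-size set of terms, which together accept all inputs of intermediate weight. These terms must not make it easy for a small formula to separate the remaining light inputs from the remaining heavy ones.

In this subsection and the next, $n=BD$ is sufficiently large, where $B\ge1$ and $D\ge24$ are integers. We partition $[n]$ into $B$ \emph{blocks} of size $D$. A \emph{rule} is a triple $(a,b,T)$, where $a\ne b$ lie in the same block and $T\subseteq[n]$. It stands for the implication
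\[
x_a\wedge x_b\ \Longrightarrow\ \bigvee_{u\in T}x_u .
\]
Thus, $x$ \emph{violates} the rule if $a,b\in x$ and $T\cap x=\emptyset$. Violating a given rule is expressed by a single term.

\begin{lemma}\label{lem:rules}
There is a list of at most $n^4/2$ rules with the following properties.
\begin{enumerate}
\item Every input $x$ with $2B<|x|\le n/2$ violates some rule.
\item For every $Z\subseteq[n]$ with $|Z|\le n/32$, fewer than $n/64$ of the rules $(a,b,T)$ have $T\subseteq Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\lceil\log n\rceil$ and $L=2^k\lceil4\ln n\rceil$. For each unordered pair $\{a,b\}$ within a block, create $L$ rules. In each rule, $T$ is the set of values of $k$ uniform draws from $[n]$, and all draws are independent. There are fewer than $n^2/2$ pairs, and $2^k<2n$. So the number $M$ of rules is at most $n^3\lceil4\ln n\rceil\le n^4/2$.

For the first property, fix $x$ of size $s$, where $2B<s\le n/2$. Let $s_1,\dots,s_B$ be the sizes of its intersections with the blocks. The number of pairs in $x$ that lie within a block is
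\[
\sum_{i=1}^B\binom{s_i}{2}\ \ge\ \sum_{i=1}^B(s_i-1)\ =\ s-B\ >\ \frac s2 .
\]
Each rule belonging to such a pair is violated by $x$ with probability $(1-s/n)^k\ge2^{-k}$, independently of the others. Hence, $x$ violates no rule with probability at most
\[
(1-2^{-k})^{Ls/2}\le e^{-2s\ln n}=n^{-2s}.
\]
There are at most $n^s$ inputs of size $s$, so the first property fails with probability at most $\sum_{s\ge1}n^{-s}=1/(n-1)$.

For the second property, fix $Z$, and let $j=\lceil n/64\rceil$. A given rule has $T\subseteq Z$ with probability at most $32^{-k}\le n^{-5}$. The probability that at least $j$ rules do is at most $(Mn^{-5})^j\le n^{-n/64}$. So the second property fails with probability at most $2^nn^{-n/64}$.

For large $n$, the two failure probabilities sum to less than $1$.
\end{proof}

Fix such a list, and call an input \emph{valid} if it violates no rule. A valid input is either \emph{light}, meaning $|x|\le2B$, or \emph{heavy}, meaning $|x|>n/2$. Our median will be the function
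\[
f(x):=\begin{cases}0&\text{if $x$ is valid and heavy,}\\ 1&\text{otherwise.}\end{cases}
\]

The second property of the rules implies that the zeros of $f$ are plentiful: seeing a small constant fraction of the variables set to $0$ cannot rule them out. The proof is a closure argument based on expansion, of a kind familiar from lower bounds for resolution (see, e.g., \cite{bw01}).

\begin{lemma}\label{lem:repair}
Let $P,N\subseteq[n]$ be disjoint. Suppose that $P$ has at most one element in each block, and that $|N|\le n/128$. Then there is an input $x$ with $f(x)=0$, $P\subseteq x$, and $N\cap x=\emptyset$.
\end{lemma}

\begin{proof}
Start with $Z=N$. As long as the input $[n]\setminus Z$ violates some rule $(a,b,T)$, choose one of $a,b$ that is not in $P$, and add it to $Z$. Such an element exists because $a$ and $b$ lie in the same block.

The set $Z$ only grows, and remains disjoint from $P$. Once a rule has been treated, it is never violated again, and its set $T$ remains inside $Z$.

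Suppose that the process runs for $\lceil n/64\rceil$ steps. At that point,
\[
|Z|\le\frac n{128}+\frac n{64}+1\le\frac n{32},
\]
and $Z$ contains the sets $T$ of at least $n/64$ different rules. This contradicts Lemma~\ref{lem:rules}. So the process stops earlier, with $|Z|\le n/32$. The input $x=[n]\setminus Z$ is then valid and heavy, contains $P$, and avoids $N$.
\end{proof}

\subsection{A Median Without Small Formulas}

The next two lemmas establish the two properties that the teacher needs.

\begin{lemma}\label{lem:size}
Every DNF formula for $f$ has at least $e^{B/128}$ terms. Every CNF formula for $f$ has more than $2^{\lfloor n/128\rfloor}$ clauses.
\end{lemma}

\begin{proof}
Call an input a \emph{transversal} if it has exactly one element in each block. A transversal has size $B\le n/2$, so $f$ accepts it.

Fix a DNF formula for $f$, and one of its terms that accepts some transversal. Let $P$ and $N$ be the sets of unnegated and negated variables of this term. They are disjoint, and $P$ has at most one element in each block. If $|N|\le n/128$, then Lemma~\ref{lem:repair} provides a zero of $f$ that the term accepts, which is impossible. Hence, $|N|>n/128$.

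Let $N_i$ be the part of $N$ in block $i$. The term accepts a uniformly random transversal with probability at most
\[
\prod_{i=1}^B\Bigl(1-\frac{|N_i|}{D}\Bigr)\le e^{-|N|/D}\le e^{-B/128}.
\]
Every transversal is accepted by some term, which proves the first claim.

Now fix a CNF formula for $f$, and discard all clauses that are always true. For each remaining clause, let $F$ be its set of negated variables. The input $F$ falsifies the clause, so $f(F)=0$ and $|F|>n/2$.

Let $N$ consist of $j=\lfloor n/128\rfloor$ independent uniform draws from $[n]$. It misses a given $F$ with probability less than $2^{-j}$. If there were at most $2^j$ clauses, some $N$ would therefore meet every $F$. Then every input avoiding $N$ would satisfy all clauses, contradicting Lemma~\ref{lem:repair} with $P=\emptyset$.
\end{proof}

\begin{lemma}\label{lem:vote}
For every integer $t\ge n^4$, there is a distribution $\mu$ on DNF formulas with at most $t$ terms, each having at most two unnegated variables, such that
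\[
\Phi_\mu(f)\le\max\{2^{-n},\ t^{-D/24}\}.
\]
\end{lemma}

\begin{proof}
Let $w=\lfloor(D\ln t)/8\rfloor$. A \emph{random term} is obtained by drawing $w$ variables independently and uniformly, and taking the conjunction of their negations. It accepts an input $x$ with probability $(1-|x|/n)^w$.

Let $g$ be the disjunction of $\lfloor t/2\rfloor$ independent random terms and the violation terms of all rules. It has at most $t/2+n^4/2\le t$ terms, each with at most two unnegated variables. Let $\mu$ be the distribution of $g$. By Lemma~\ref{lem:rules}, every input $x$ falls into one of three cases.

\begin{itemize}
\item If $x$ is not valid, then $g(x)=f(x)=1$ with certainty.

\item If $x$ is valid and light, then $f(x)=1$ and $|x|/n\le2/D$. Since $1-z\ge e^{-2z}$ for $0\le z\le\frac12$, each random term accepts $x$ with probability at least $e^{-4w/D}\ge t^{-1/2}$. Therefore,
\[
\Pr[g(x)=0]\le e^{-\lfloor t/2\rfloor/\sqrt t}\le e^{-\sqrt t/3}\le e^{-n^2/3}\le2^{-n}.
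\]

\item If $x$ is valid and heavy, then $f(x)=0$. No violation term accepts $x$, and each random term does so with probability at most $2^{-w}$. Using $(\ln2)/8\ge1/12$ and $D\ge24$, we get
\[
\Pr[g(x)=1]\le\frac t2\cdot2^{-w}\le t\cdot2^{-(D\ln t)/8}\le t^{1-D/12}\le t^{-D/24}.\qedhere
\]
\end{itemize}
\end{proof}

It remains to choose the block size. We return to the setting of Theorem~\ref{thm:main}, in which $n$ need not be a multiple of $B$.

\begin{proof}[Proof of Proposition~\ref{prop:median}]
Let $B=\lceil128\log m\rceil\le129\log m$, let $D=\lfloor n/B\rfloor$, and let $n'=BD$. Because $\log m\le n/10^4$, we have $D\ge24$. Also,
\[
\frac n2\le n'\le n\qquad\text{and}\qquad D\ge\frac n{2B}\ge\frac n{258\log m}.
\]
Construct $f$ and $\mu$ on the first $n'$ variables, ignoring the others. Ignored variables affect neither $\Phi_\mu(f)$ nor the minimum number of terms or clauses of $f$.

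We have $e^{B/128}\ge e^{\log m}>m$ and $2^{\lfloor n'/128\rfloor}\ge m$. So $f\notin\Hyp_m$ by Lemma~\ref{lem:size}.

Since $t\le m$, we have $\Lambda\le n$, and hence $2^{-n'}\le2^{-\Lambda/2}$. The lower bound on $D$ gives $t^{-D/24}\le2^{-\Lambda/6192}$. Lemma~\ref{lem:vote} now completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Part 2]
Apply Theorem~\ref{thm:teacher} to the distribution and function of Proposition~\ref{prop:median}. Because $\Lambda\ge10^4\log t$ and $t$ is large, the number of queries is at least
\begin{equation}\label{eq:count}
\tfrac12\cdot2^{\Lambda/6192}-1\ \ge\ 2^{\Lambda/10^4}.
\end{equation}
\end{proof}

\section{Application II: Learning Restricted Formulas}\label{sec:restricted}

The best-known positive results on proper learning restrict the signs of the literals, the number of occurrences of each variable, or the number of terms. We show that the lower bound survives restrictions of all three kinds. In each case, the learner may use membership queries, and its proposals may be general DNF or CNF formulas.

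\subsection{Few Unnegated Variables}

Angluin, Frazier and Pitt~\cite{afp92} gave a polynomial-time proper learning algorithm for Horn formulas, i.e., CNF formulas with at most one unnegated variable per clause. Allowing a second one makes the number of queries exponential.

\begin{corollary}\label{cor:horn}
Under the assumptions of Theorem~\ref{thm:main}, consider CNF formulas with at most $t$ clauses, each having at most two unnegated variables. Learning them with proposals from $\Hyp_m$ requires at least $2^{\Lambda/10^4}$ queries.
\end{corollary}

\begin{proof}
In Proposition~\ref{prop:median}, replace every function $g$ by its dual $x\mapsto\neg g([n]\setminus x)$. This exchanges conjunctions with disjunctions and preserves the sign of each literal. It maps $\Hyp_m$ onto itself and preserves the dissent. Theorem~\ref{thm:teacher} and Inequality~\eqref{eq:count} apply as before.
\end{proof}

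\subsection{Few Occurrences}

A formula is \emph{read-$k$} if each variable occurs in it at most $k$ times. Read-twice DNF formulas are properly learnable in polynomial time~\cite{pr95}. Read-thrice DNF formulas are not learnable with polynomially many queries if the proposals must be read-thrice as well~\cite{hr05}. We remove this restriction on the proposals.

\begin{corollary}\label{cor:thrice}
For sufficiently large $\ell$, learning read-thrice DNF formulas on $\ell$ variables requires at least $2^{\ell^{1/10}}$ queries, even if proposals may have $2^{\ell^{1/10}}$ terms or clauses.
\end{corollary}

\begin{proof}
Take $\mu$ and $f$ from Proposition~\ref{prop:median}, with $n=\lfloor\ell^{1/5}\rfloor$, $t=n^4$, and $m=2^{\ell^{1/10}}$. For large $\ell$, these parameters are admissible and $\Lambda\ge10^4\ell^{1/10}$.

We use the standard device of copying variables (see, e.g., \cite{ak95}). Replace each variable $x_i$ by copies $x_{i,1},\dots,x_{i,t}$. This needs $nt\le\ell$ variables, and the others are ignored. Call an input \emph{consistent} if, for each $i$, all copies of $x_i$ agree. Let $f'$ equal $1$ on inconsistent inputs, and equal $f$ of the common values on consistent ones.

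Given a formula $g$ in the support of $\mu$, first delete contradictory terms and repeated literals. Form $g'$ by writing the $j$th term of $g$ in the $j$th copies, and adding the terms $x_{i,j}\wedge\neg x_{i,j+1}$ for all $i$ and $j$, with the second index taken modulo $t$. The formula $g'$ is read-thrice.

The added terms accept exactly the inconsistent inputs, and $g'$ agrees with $g$ on the consistent ones. So the dissent of $f'$ under the distribution of $g'$ equals $\Phi_\mu(f)$. Identifying all copies of each variable turns a formula for $f'$ into one for $f$, so $f'\notin\Hyp_m$. Finally, every read-thrice DNF formula belongs to $\Hyp_m$, since $3\ell\le m$. Theorem~\ref{thm:teacher} and Inequality~\eqref{eq:count} give the claim.
\end{proof}

\subsection{Few Terms}

On $\ell$ variables, DNF formulas with $\log\ell$ terms are properly learnable with polynomially many queries~\cite{hr05}. With polylogarithmically many terms, this fails for proposals of every polynomial size.

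\begin{corollary}\label{cor:few}
Learning DNF formulas with $O(\log^8\ell)$ terms on $\ell$ variables requires $\ell^{\Omega(\sqrt{\log\log\ell})}$ queries or proposals with $\ell^{\Omega(\sqrt{\log\log\ell})}$ terms or clauses.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:median} on $n=\lceil\log^2\ell\rceil$ of the variables, with $t=n^4$ and $m=2^{\sqrt{n\log t}}$. Then $\Lambda=\log m=\Theta(\log\ell\sqrt{\log\log\ell})$, and Theorem~\ref{thm:teacher} applies.
\end{proof}

\section{Discussion and Conclusions}\label{sec:conclusions}

We showed that a weighted median of small DNF formulas can be supported almost unanimously at every input, and still require exponentially large formulas of depth two. Consequently, DNF formulas do not have polynomial certificates, and rounding the median is an optimal way to learn them properly, up to a constant factor in the exponent. Together with~\cite{bcgkt96}, this shows that three is the least depth of polynomial-size proposals with which DNF formulas can be learned from polynomially many queries.

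The lower bound relies on the restriction on proposals, and says nothing about polynomial-time learning with arbitrary proposals. It also relies on the teacher's freedom to choose counterexamples. With random counterexamples, every finite class is properly learnable with $O(\log|\Sigma|)$ queries in expectation~\cite{ad20}, and Braverman et al.~\cite{blmmn26} obtain such guarantees for a broader family of symmetric teachers.

The most natural remaining question concerns decision trees. Can they be learned with polynomially many queries when proposals must be trees of polynomial size? Our construction does not answer this. A DNF formula can test each rule with one term, and we see no way for a small tree to test all of them.

Finally, our tradeoff assumes $t\ge n^4$, because the rules themselves take up that many terms in our analysis. A more economical set of rules would extend it to smaller targets, and would narrow the gap between $\log\ell$ and $\log^8\ell$ terms left by Corollary~\ref{cor:few}.

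\begin{thebibliography}{99}

\bibitem{angluin88}
D.~Angluin. Queries and concept learning. \emph{Machine Learning}, 2, 1988.

\bibitem{angluin90}
D.~Angluin. Negative results for equivalence queries. \emph{Machine Learning}, 5, 1990.

\bibitem{ad20}
D.~Angluin and T.~Dohrn. The power of random counterexamples. \emph{Theoretical Computer Science}, 808, 2020.

\bibitem{afp92}
D.~Angluin, M.~Frazier, and L.~Pitt. Learning conjunctions of Horn clauses. \emph{Machine Learning}, 9, 1992.

\bibitem{ak95}
D.~Angluin and M.~Kharitonov. When won't membership queries help? \emph{Journal of Computer and System Sciences}, 50, 1995.

\bibitem{afks06}
M.~Arias, A.~Feigelson, R.~Khardon, and R.~A. Servedio. Polynomial certificates for propositional classes. \emph{Information and Computation}, 204, 2006.

\bibitem{bw01}
E.~Ben-Sasson and A.~Wigderson. Short proofs are narrow---resolution made simple. \emph{Journal of the ACM}, 48, 2001.

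\bibitem{blmmn26}
M.~Braverman, R.~Livni, Y.~Mansour, S.~Moran, and K.~Nissim. Learning from equivalence queries, revisited. arXiv:2604.04535, 2026.

\bibitem{bcgkt96}
N.~H. Bshouty, R.~Cleve, R.~Gavald\`a, S.~Kannan, and C.~Tamon. Oracles and queries that are sufficient for exact learning. \emph{Journal of Computer and System Sciences}, 52, 1996.

\bibitem{ek17}
E.~Emamjomeh-Zadeh and D.~Kempe. A general framework for robust interactive learning. In \emph{Advances in Neural Information Processing Systems}, 2017.

\bibitem{eks16}
E.~Emamjomeh-Zadeh, D.~Kempe, and V.~Singhal. Deterministic and probabilistic binary search in graphs. In \emph{Proc.\ ACM Symposium on Theory of Computing}, 2016.

\bibitem{feldman09}
V.~Feldman. Hardness of approximate two-level logic minimization and PAC learning with membership queries. \emph{Journal of Computer and System Sciences}, 75, 2009.

\bibitem{hegedus95}
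T.~Heged\H{u}s. Generalized teaching dimensions and the query complexity of learning. In \emph{Proc.\ Conference on Computational Learning Theory}, 1995.

\bibitem{hprw96}
L.~Hellerstein, K.~Pillaipakkamnatt, V.~Raghavan, and D.~Wilkins. How many queries are needed to learn? \emph{Journal of the ACM}, 43, 1996.

\bibitem{hr05}
L.~Hellerstein and V.~Raghavan. Exact learning of DNF formulas using DNF hypotheses. \emph{Journal of Computer and System Sciences}, 70, 2005.

\bibitem{littlestone88}
N.~Littlestone. Learning quickly when irrelevant attributes abound: A new linear-threshold algorithm. \emph{Machine Learning}, 2, 1988.

\bibitem{pr95}
K.~Pillaipakkamnatt and V.~Raghavan. Read-twice DNF formulas are properly learnable. \emph{Information and Computation}, 122, 1995.

\end{thebibliography}

\end{document}
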